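\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\epsilon}
\newcommand{\g}{\gamma}
\renewcommand{\d}{\delta}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\supp}{supp}

\title{A Tight Bound for Blowups of the Tetrahedron}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The regularity method shows that an $n$-vertex $3$-uniform hypergraph with a positive density of copies of $H$ contains a large blowup of $H$. It says very little about how large, since Moshkovitz and Shapira proved that regular partitions may need a wowzer-type number of parts. The expected size of the blowup is $(\log n)^{1/2}$, whereas a classical theorem of Erd\H{o}s gives $(\log n)^{1/(h-1)}$ when $H$ has $h$ vertices.

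We prove the expected bound for the tetrahedron, which settles the first case of a problem of R\"odl and Schacht and of Conlon, Fox and Sudakov. For every other $H$ we obtain $(\log n)^{2/5}$, so the exponent does not decay with $h$. We also determine the optimal dependence on the density in Nikiforov's blowup theorem for graphs. The main tool is a local regularity lemma whose loss is quasi-polynomial.
\end{abstract}

\section{Introduction}

A basic use of Szemer\'edi's regularity lemma, and of its extension to $k$-uniform hypergraphs (\emph{$k$-graphs}) \cite{Gowers,NRS,RSk}, is to turn many copies of a small structure into one copy of a large one. The \emph{blowup} $H[t]$ of a $k$-graph $H$ is obtained by replacing each vertex with $t$ vertices and each edge with a complete $k$-partite $k$-graph. If $H$ has $h$ vertices and an $n$-vertex $k$-graph $G$ has $\g n^h$ labeled copies of $H$, then $G$ contains $H[t]$ for some $t$ that tends to infinity with $n$. This principle underlies the Erd\H{o}s--Stone theorem and much of hypergraph Tur\'an theory.

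Regular partitions are far too expensive to reveal the true order of $t$. Moshkovitz and Shapira \cite{MS} showed that the Ackermann-type bounds of the hypergraph regularity lemma cannot be avoided; for $3$-graphs the bound is of wowzer type. After their theorem, good bounds for an application have to come from a cheaper substitute for the lemma. The blowup problem is a demanding test of any substitute, since a polynomial loss in the \emph{logarithm} of the number of parts already changes the answer.

For graphs, Nikiforov \cite{N1,N2} proved that $t=\Omega(\log n)$, extending the sharp Erd\H{o}s--Stone theorem of Bollob\'as and Erd\H{o}s \cite{BE}. For $k$-graphs, random examples show that one cannot guarantee more than $O((\log n)^{1/(k-1)})$. R\"odl and Schacht \cite{RS} and Conlon, Fox and Sudakov \cite{CFS1,CFS2} asked whether this is the truth. A Ramsey-type version for $3$-graphs was proved in \cite{CFS1}. For the density problem, the best general bound we know of comes from applying a theorem of Erd\H{o}s \cite{Erdos} to the $h$-graph formed by the copies of $H$, and it gives $t=\Omega((\log n)^{1/(h-1)})$. The first complete hypergraph for which the two exponents differ is the tetrahedron $K_4^{(3)}$, where they are $1/3$ and $1/2$. We close this gap.

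\begin{theo}[Main result]\label{theo:tetra}
There are $c,C>0$ such that the following holds for every $3$-graph $H$ on four vertices, and in particular for the tetrahedron. Every $n$-vertex $3$-graph with at least $\g n^4$ labeled copies of $H$ contains $H[t]$ with
$$t=\big\lfloor c\g^{C}\sqrt{\log n}\big\rfloor .$$
\end{theo}

For larger $H$ we replace $1/(h-1)$ by an absolute constant.

\begin{theo}\label{theo:all}
For every $h$ there are $c,C>0$ such that the following holds for every $3$-graph $H$ on $h$ vertices. Every $n$-vertex $3$-graph with at least $\g n^h$ labeled copies of $H$ contains $H[t]$ with
$$t=\big\lfloor c\g^{C}(\log n)^{2/5}\big\rfloor .$$
\end{theo}

Let $\pi(H)$ denote the Tur\'an density of $H$. By supersaturation \cite{ES}, a large $3$-graph of edge density at least $\pi(H)+\eta$ has $\Omega_{H,\eta}(n^h)$ copies of $H$. This gives a quantitative Erd\H{o}s--Stone theorem for $3$-graphs.

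\begin{coro}\label{coro:ES}
For every $3$-graph $H$ and $\eta>0$, every large $n$-vertex $3$-graph of edge density at least $\pi(H)+\eta$ contains $H[t]$ with $t=\Omega((\log n)^{2/5})$. If $H$ is the tetrahedron then $t=\Omega(\sqrt{\log n})$.
\end{coro}

For graphs, the remaining question is how the constant in Nikiforov's theorem depends on $\g$. His proof gives a power of $\g$, while random graphs only rule out more than $O(1/\log(1/\g))$. The constant was improved in \cite{RS,FLW}; see also the recent paper \cite{FWZ}. Gir\~ao, Hunter and Wigderson \cite{GHW} obtained the conjectured order $1/\log(1/\g)$ for triangle-free $H$. Our method gives it for all $H$.

\begin{theo}\label{theo:graph}
For every $h$ there is $c>0$ such that the following holds for every graph $H$ on $h$ vertices, every $0<\g\le1/2$ and every $n\ge n_0(h,\g)$. Every $n$-vertex graph with at least $\g n^h$ labeled copies of $H$ contains $H[t]$ with
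$$t=\Big\lfloor \frac{c\log n}{\log(1/\g)}\Big\rfloor .$$
\end{theo}

We next describe the main ideas and where they come from.

\paragraph{Why does the exponent decay with $h$?}
Erd\H{o}s's argument chooses the classes of the blowup one after another. It treats the tuples that extend the chosen classes as an arbitrary set, so each class multiplies the logarithm of the density of this set by $t$. But the set is not arbitrary. The chosen classes impose only $O(t^2)$ conditions on each remaining vertex and $O(t)$ conditions on each remaining pair. To use this, one has to regularize graphs of density $e^{-O(t)}$ while shrinking the vertex sets by a factor of only $e^{-O(t^2)}$. Moreover, the edges of the $3$-graph must not be lost in the process.

\paragraph{A regularity lemma without partitions:}
Our regularity lemma produces a single weighted configuration. We obtain it by maximizing the density of the copies of $H$ minus an entropy penalty. Finding a regular pair by maximizing a penalized density goes back to Koml\'os (see \cite{KS}), and local forms of regularity were used to save on bounds in \cite{DLR,GSW}. The feature we need is that the lemma preserves the average of an arbitrary bounded function of all the coordinates.

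The resulting graphs are \emph{spread}, meaning that no rectangle is much denser than average. This is a variant of the notion used by Kelley and Meka \cite{KM}, Kelley, Lovett and Meka \cite{KLM} and Kelley and Lyu \cite{KL}. We take the positivity and decoupling arguments for spread graphs from these papers and from \cite{FHHK}. The exponent $2/5$ also needs a comparison with Gaussian vectors, in the spirit of Sidel'nikov's inequality \cite{Sid}.

\paragraph{How do we avoid a counting lemma for triples?}
We do not look for a blowup directly. We look for sets $X_1,\dots,X_h$ spanning many copies of $H$, such that whether a triple in $X_i\times X_j\times X_l$, $i<j<l$, is an edge depends only on its vertex in $X_i$. A blowup is then obtained by shrinking each set by a constant factor, much as in \cite{N1,CFS1}. As a result, the only configurations we ever count are stars in graphs.

\paragraph{How tight are the bounds?}
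In a random $3$-graph with edge probability $p<1$, the expected number of blowups of an edge with classes of size $t$ is at most $n^{3t}p^{t^3}$. Hence the order $\sqrt{\log n}$ in Theorem~\ref{theo:tetra} and Corollary~\ref{coro:ES} is optimal. The same computation for graphs shows that Theorem~\ref{theo:graph} is optimal up to the value of $c$ whenever $H$ has an edge.

We do not settle the whole problem. For general $3$-graphs a gap remains between $2/5$ and $1/2$, and we prove nothing for $k\ge4$. Our results also do not improve the bounds in the hypergraph removal lemma.

\subsection{Paper overview}

Section~\ref{sec:define} contains the definitions, the statements of our three lemmas, and an overview of how they fit together. Theorems~\ref{theo:tetra} and~\ref{theo:all} are proved in Section~\ref{sec:main}, and Theorem~\ref{theo:graph} in Section~\ref{sec:graph}. The counting lemma is proved in Appendix~\ref{sec:appendix}.

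\section{Spreadness and Proof Overview}\label{sec:define}

All sets are finite and logarithms are natural. We fix $h$, and all constants, including those in $O(\cdot)$, depend only on $h$. A product of no sets is a single point.

Let $Q$ be a probability measure on $V_0\times\dots\times V_r$, with marginals $\mu_0,\dots,\mu_r$, and let $\mu$ be their product. The \emph{total correlation} of $Q$ is $I(Q)=\E_Q\log(Q/\mu)\ge0$. Since relative entropy is nonnegative,
\begin{equation}\label{eq:I}
I(Q)\le \E_Q\log(Q/\mu')\qquad\text{for every product probability measure }\mu' .
\end{equation}

\subsection{Weightings and spread pairs}

Throughout, $0<\e\le1/2$ is a parameter, and we put
$$q=\lfloor 1/(2\e)\rfloor\ge 1/(4\e).$$

\begin{definition}[Weighting]
Let $\Gamma$ be a graph on $\{0,\dots,r\}$. A \emph{$\Gamma$-weighting} $w$ of $V_0\times\dots\times V_r$ consists of functions $w_i\colon V_i\to[0,1]$ for all $i$, and $w_{ij}\colon V_i\times V_j\to[0,1]$ for all $ij\in\Gamma$, whose product is not identically zero. Let $\|w\|$ be the uniform average of this product, and let $Q_w$ be the probability measure proportional to it. The \emph{cost} of $w$ is
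$$\cost(w)=I(Q_w)+\e\log(1/\|w\|).$$
If the edges of $\Gamma$ are $01,\dots,0r$, we call $w$ a \emph{star weighting}.
\end{definition}

Thus restricting a class to a small subset is cheap, while correlating two classes is expensive. The \emph{pair densities} of $w$ are the functions $f_{ij}=Q_{ij}/(\mu_i\mu_j)$, where $Q_{ij}$ and $\mu_i$ are the marginals of $Q_w$. We regard them as functions on $\supp\mu_i\times\supp\mu_j$, extended by zero when needed.

\begin{definition}[Spreadness]\label{def:spread}
Let $X,Y$ be probability spaces. A function $f\colon X\times Y\to[0,e^L]$ is \emph{$(\e,L)$-spread} if $\E_xf(x,y)=1$ for every $y$, $\E_yf(x,y)=1$ for every $x$, and all $\phi\colon X\to[0,1]$ and $\psi\colon Y\to[0,1]$ satisfy
$$\big(\E_{x,y}f(x,y)\phi(x)\psi(y)\big)^{1+\e}\le e^{\e}\cdot\E\phi\cdot\E\psi .$$
\end{definition}

\subsection{The regularity lemma and the counting lemma}

Given $L\ge3$ and a function $\Psi\colon V_0\times\dots\times V_r\to[0,1]$, define the \emph{value} of a weighting by
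$$\val(w,\Psi)=\E_{Q_w}\Psi-\frac3L\cost(w).$$
It is always at most $1$.

\begin{lemma}[Regularity lemma]\label{lemma:reg}
Let $w^0$ be a $\Gamma$-weighting with $\val(w^0,\Psi)\ge0$. Then there is a $\Gamma$-weighting $w$ such that:
\begin{enumerate}
\item $\val(w,\Psi)\ge\val(w^0,\Psi)$, and each function of $w$ vanishes wherever the corresponding function of $w^0$ does;
\item the marginals of $Q_w$ satisfy $\mu_i\le e^{L/\e}/|V_i|$;
\item for every $ij\in\Gamma$, the pair density $f_{ij}$ is $(\e,L)$-spread with respect to $\mu_i,\mu_j$.
\end{enumerate}
\end{lemma}

For functions $f_j\colon X\times Y_j\to[0,\infty)$, $1\le j\le r$, the \emph{star count} is the function
$$Z(y_1,\dots,y_r)=\E_x\prod_{j=1}^rf_j(x,y_j).$$
Its norms are taken in the product probability space $Y_1\times\dots\times Y_r$. If the $f_j$ are spread then $\E Z=1$, and if also $r\le1$ then $Z\equiv1$.

\begin{lemma}[Counting lemma]\label{lemma:count}
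There is $c_0>0$ such that the following holds. Let $L\ge1$, and let $Z$ be the star count of $r$ functions that are $(\e,L)$-spread. Then
\begin{equation}\label{eq:upper}
\E Z^q\le e^{r^2L}.
\end{equation}
If $r\le h$ and $\e L\le c_0$, then
\begin{equation}\label{eq:L2}
\|Z-1\|_2=O(\e\sqrt L).
\end{equation}
If in addition $p$ is an even integer with $L\le p\le q$ and $\e Lp\le1$, then
\begin{equation}\label{eq:Lp}
\|Z-1\|_p=O(\e p).
\end{equation}
\end{lemma}

\subsection{The core lemma and proof overview}

The next lemma constructs one class of the blowup. It finds many vertices that look alike to the remaining classes, while nearly preserving the average of $\Psi$.

\begin{lemma}[Core lemma]\label{lemma:core}
There are $0<c_1\le 1/2$ and $C_1\ge3$ such that the following holds. Let $0\le r<h$, $T\ge1$, $m\ge T$, $\d>0$, $L\ge m/\d$ and $\e\le c_1/L$, and assume that
\begin{equation}\label{eq:cases}
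r\le1\qquad\text{or}\qquad\e T\sqrt L\le\d .
\end{equation}
Let $w$ be a star weighting of $V_0\times\dots\times V_r$ with $\cost(w)\le m$, where $|V_0|\ge e^{2L/\e}$. Let $\Psi$ take values in $[0,1]$ and satisfy $\E_{Q_w}\Psi\ge C_1\d$. Let $\chi_0$ be a coloring of $V_0$ with at most $e^{m/\e}$ colors, and for $1\le j\le r$ let $\chi_j$ be a coloring of $V_0\times V_j$ with at most $e^m$ colors.

Then there are distinct $x^1,\dots,x^T\in V_0$ and a product probability measure $\nu=\nu_1\times\dots\times\nu_r$ such that:
\begin{enumerate}
\item\label{it:dense} $\nu_j\le e^{L/\e}/|V_j|$ for every $j$;
\item\label{it:colors} for every $y\in\supp\nu$, each $(x^a,y)$ lies in $\supp Q_w$, and the colors $\chi_0(x^a)$ and $\chi_j(x^a,y_j)$ do not depend on $a$;
\item\label{it:payoff} $\frac1T\sum_a\E_{y\sim\nu}\Psi(x^a,y)\ge\E_{Q_w}\Psi-C_1\d$.
\end{enumerate}
\end{lemma}

\paragraph{Where does the exponent $2/5$ come from?}
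We first fix all the colors. We then pick the vertices $x^a$ one by one, restricting each remaining class to the neighborhood of the new vertex and regularizing again. Each pick distorts the measure by the factor $Z$, so we need $\|Z-1\|_2$ to be about $1/T$. In our applications $L$ has order $T$, so by~(\ref{eq:L2}) we may take $\e$ of order $T^{-3/2}$. The lemma then needs $\log n$ to be of order $L/\e\approx T^{5/2}$.

\paragraph{What is special about the tetrahedron?}
The first class of the blowup can be chosen for free. For the last two we have $r\le1$, so $\e$ may have order $1/T$. This leaves only the second class. There $Z$ is a function of a pair of vertices, and we can cancel the distortion exactly by reweighting that pair.

\section{Proof of Theorems~\ref{theo:tetra} and~\ref{theo:all}}\label{sec:main}

We begin with the cost of fixing a color. Conditioning $Q_w$ on the color of a vertex, or of a pair $ij\in\Gamma$, corresponds to multiplying $w_i$ or $w_{ij}$ by an indicator function.

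\begin{claim}\label{claim:condition}
Color $V_i$, or $V_i\times V_j$ for some $ij\in\Gamma$, with $K$ colors. Choose a color with its probability under $Q_w$ and condition on it. Then the average of $\Psi$ is preserved in expectation. The expected increase in cost is at most $\e\log K$ for a coloring of $V_i$, and at most $2\log K$ for a coloring of $V_i\times V_j$.
\end{claim}

\begin{proof}
The first assertion is clear. Let $\beta$ be the probability of the chosen color, so that $\E\log(1/\beta)\le\log K$. The quantity $\log(1/\|w\|)$ increases by $\log(1/\beta)$. By~(\ref{eq:I}) with $\mu'=\mu$, the expected total correlation is at most $I(Q_w)+\E\log(1/\beta)$. For a coloring of $V_i$ we may instead let $\mu'$ be $\mu$ conditioned on the color, and then the bound is $I(Q_w)$.
\end{proof}

\subsection{Proof of the regularity lemma}

\begin{proof}[Proof of Lemma~\ref{lemma:reg}]
Let $w$ maximize the value among the weightings that vanish wherever $w^0$ does. A maximizer exists because the value is continuous and tends to $-\infty$ as $\|w\|\to0$. This gives the first item. Since the value is nonnegative, $\cost(w)\le L/3$. Hence $Q=Q_w$ is at most $1/\|w\|\le e^{L/\e}$ times the uniform measure, which gives the second item.

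Fix $ij\in\Gamma$. Define $U=\frac L3\Psi-\log(Q/\mu)$ on $\supp Q$, and for $\xi\in\supp Q_{ij}$ put
$$g(\xi)=\E_Q[U\mid (x_i,x_j)=\xi]-\E_QU .$$
Suppose we multiply $w_{ij}$ by a function $\theta\colon V_i\times V_j\to[0,1]$ with $\beta=\E_Q\theta>0$. The new measure is $Q'=Q\theta/\beta$, and $\|w\|$ is multiplied by $\beta$. The maximality of $w$ and~(\ref{eq:I}) give, for every product probability measure $\mu'$,
\begin{equation}\label{eq:opt}
\E_{Q'}g-\E_{Q'}\log(\theta/\beta)+\E_{Q'}\log(\mu'/\mu)+\e\log\beta\le0 .
\end{equation}

First take $\mu'=\mu$ and $\theta=1-s\one_{\{\xi\}}$, with $s\to0^+$. The second term of~(\ref{eq:opt}) is $O(s^2)$, and $\E_Qg=0$. So~(\ref{eq:opt}) reads $-sQ_{ij}(\xi)(g(\xi)+\e)+O(s^2)\le0$, and we conclude that
\begin{equation}\label{eq:g}
g\ge-\e .
\end{equation}

Next take $\theta=\phi(x_i)\psi(x_j)$ and $\mu'=\mu\theta/(\E\phi\,\E\psi)$. Then $\beta=\E_\mu f_{ij}\phi\psi$, and~(\ref{eq:opt}) and~(\ref{eq:g}) give
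$$(1+\e)\log\beta\le\e+\log(\E\phi\,\E\psi).$$
This is the inequality in Definition~\ref{def:spread}, which is trivial if $\beta=0$.

The rows and columns of $f_{ij}$ have average $1$ by definition. Finally, the nonnegativity of relative entropy and~(\ref{eq:g}) give
$$\log f_{ij}(\xi)\le\E_Q[\log(Q/\mu)\mid\xi]\le\frac L3-\E_QU+\e\le\frac L3+I(Q)+\e\le L,$$
which completes the proof.
\end{proof}

\subsection{The key argument}

Under a star weighting, the coordinates $y_1,\dots,y_r$ are independent given the coordinate $x\in V_0$. Writing $f_j=f_{0j}$, we therefore have
\begin{equation}\label{eq:star}
Q_w(x,y)=\mu(x,y)F(x,y),\qquad\text{where }F(x,y)=\prod_{j=1}^rf_j(x,y_j).
\end{equation}
In particular $I(Q_w)=\E_{Q_w}\log F$, and the law of $y$ has density $Z$ with respect to $\mu_1\times\dots\times\mu_r$.

\begin{proof}[Proof of Lemma~\ref{lemma:core}]
Put $\alpha=\E_{Q_w}\Psi$. Condition on all the colors $\chi_0,\dots,\chi_r$. By Claim~\ref{claim:condition} the expected cost is $O(m)=O(\d L)$. So some choice of colors gives a star weighting $w^0$ with $\val(w^0,\Psi)\ge\alpha-O(\d)$.

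Having chosen $x^1,\dots,x^s$, we define
$$\Psi_s(x,y)=\frac1T\Big(\sum_{a\le s}\Psi(x^a,y)+(T-s)\Psi(x,y)\Big).$$
We will choose the vertices, together with star weightings $w^1,\dots,w^T$, so that
\begin{equation}\label{eq:step}
\val(w^{s+1},\Psi_{s+1})\ge\val(w^s,\Psi_s)-O(\d/T).
\end{equation}
If $C_1$ is large enough, all these values are at least $\d$.

Suppose $w^s$ is given. Apply Lemma~\ref{lemma:reg} to $w^s$ and $\Psi_s$, call the result $\bar w$, and use the notation of~(\ref{eq:star}) for $Q=Q_{\bar w}$. Put $\sigma=\|Z-1\|_2$ and $\kappa=\E Z^2=1+\sigma^2$. By~(\ref{eq:L2}) and~(\ref{eq:cases}) we have $\sigma=O(\d/T)$.

For $x'\in\supp\mu_0$, let $\bar w^{x'}$ be obtained from $\bar w$ by multiplying each vertex weight $\bar w_j$, $j\ge1$, by $e^{-L}f_j(x',\cdot)$. Put $z(x')=\E_{(x,y)\sim Q}F(x',y)>0$. Then
$$Q_{\bar w^{x'}}(x,y)=\frac{Q(x,y)F(x',y)}{z(x')}\qquad\text{and}\qquad\|\bar w^{x'}\|=e^{-rL}z(x')\|\bar w\| .$$
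Choose $x'$ with probability $\mu_0(x')z(x')/\kappa$, and then choose $(x,y)$ according to $Q_{\bar w^{x'}}$. The triple $(x,x',y)$ has density $F(x,y)F(x',y)/\kappa$ with respect to $\mu_0\times\mu$. Its law is thus symmetric in $x$ and $x'$, and $(x,y)$ has law $Q^*=QZ/\kappa$. By Cauchy--Schwarz,
\begin{equation}\label{eq:TV}
\sum_{x,y}|Q^*(x,y)-Q(x,y)|=\frac{\E\, Z|Z-\kappa|}{\kappa}\le\frac{\|Z\|_2\|Z-\kappa\|_2}{\kappa}=\sigma .
\end{equation}
We estimate the expected value of $\bar w^{x'}$ when $x^{s+1}=x'$.

\medskip\noindent\emph{The average.}
We have $\Psi_{s+1}=\Psi_s+(\Psi(x',y)-\Psi(x,y))/T$. By symmetry and~(\ref{eq:TV}), the expectation of $\Psi_{s+1}$ is $\E_{Q^*}\Psi_s\ge\E_Q\Psi_s-\sigma$.

\medskip\noindent\emph{The cost.}
The quantity $\E\log(z(x')/\kappa)$ is a relative entropy, so $\E\log z(x')\ge0$. Hence the second term of the cost grows by at most $\e rL=O(1)$ in expectation. For the first term, apply~(\ref{eq:I}) with the product of $\mu_0$ and the probability measures $\mu_jf_j(x',\cdot)$. This gives
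$$\E\, I(Q_{\bar w^{x'}})\le\E_{Q^*}\log F-\E\log z(x')\le\E_{Q^*}\log F .$$
The positive part of $\log F$ is at most $rL$. Its negative part has $Q$-average at most $1$, since $u\log(1/u)\le1$ for $u>0$. So~(\ref{eq:TV}) gives $\E_{Q^*}\log F\le I(Q)+\sigma rL+1$.

\medskip
Since $1/L\le\d/T$, the two estimates show that
$$\E\val(\bar w^{x'},\Psi_{s+1})\ge\val(\bar w,\Psi_s)-O(\sigma+1/L)\ge\val(w^s,\Psi_s)-O(\d/T).$$
The probability that $x'\in\{x^1,\dots,x^s\}$ is at most $Te^{rL+L/\e}/|V_0|\le1/L$, provided $c_1$ is small. Values never exceed $1$, so some new vertex $x^{s+1}=x'$ satisfies~(\ref{eq:step}) with $w^{s+1}=\bar w^{x'}$.

After $T$ steps, apply Lemma~\ref{lemma:reg} to $w^T$ and $\Psi_T$, and let $\nu_1,\dots,\nu_r$ be the resulting marginals. Item~\ref{it:dense} holds by that lemma. The function $\Psi_T$ depends only on $y$, and the law of $y$ is $Z\nu$ with $\|Z-1\|_2=O(\d/T)$. Together with~(\ref{eq:step}), this gives Item~\ref{it:payoff}.

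Finally, the supports of the weights only shrink. So if $y\in\supp\nu$, then the pair densities used in step $a$ are positive at every $(x^a,y_j)$, and the marginal on $V_0$ used in that step is positive at $x^a$. Hence all the functions of $w^0$ are positive at $(x^a,y)$. The colors are constant on $\supp Q_{w^0}\subseteq\supp Q_w$, so Item~\ref{it:colors} follows.
\end{proof}

\subsection{Completing the proofs}

Let $H$ have vertex set $\{1,\dots,h\}$, and let $G$ have at least $\g n^h$ labeled copies of $H$. A random choice gives disjoint sets $V_1,\dots,V_h\subseteq V(G)$ of size $N=\lfloor n/h\rfloor$ such that the set $S\subseteq V_1\times\dots\times V_h$ of labeled copies of $H$ has density at least $\g$.

Call sets $X_i\subseteq V_i$ \emph{aligned} if, for all $i<j<l$ and $u\in X_i$, either all or none of the triples in $\{u\}\times X_j\times X_l$ are edges of $G$.

\begin{claim}\label{claim:aligned}
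If $X_1,\dots,X_h$ are aligned sets of size $T$, and $S$ has density at least $\g/2$ in their product, then $G$ contains $H[\lceil\g T/2\rceil]$.
\end{claim}

\begin{proof}
Let $A_i$ be the set of $u\in X_i$ such that $\{u\}\times X_j\times X_l$ consists of edges of $G$ for every edge $\{i,j,l\}$ of $H$ with $i<j<l$. Since the sets are aligned, $S\cap\prod_i X_i=\prod_i A_i$. Hence $|A_i|\ge\g T/2$ for every $i$.
\end{proof}

We construct aligned sets in $h$ rounds. At the start of round $i$ we have $X_1,\dots,X_{i-1}$, and a star weighting of $V_i\times\dots\times V_h$ with center $V_i$. The round uses the following data.
\begin{itemize}
\item $\Psi(x_i,\dots,x_h)$ is the fraction of the tuples in $X_1\times\dots\times X_{i-1}$ that extend $(x_i,\dots,x_h)$ to a member of $S$.
\item The color of $x\in V_i$ records which pairs of vertices in $X_1\cup\dots\cup X_{i-1}$ form an edge with $x$. There are at most $2^{h^2T^2}$ colors.
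\item For $l>i$, the color of $(x,y)\in V_i\times V_l$ records which vertices in $X_1\cup\dots\cup X_{i-1}$ form an edge with $x$ and $y$. There are at most $2^{hT}$ colors.
\end{itemize}
The round will produce a set $X_i$ of size $T$, and a measure on $V_{i+1}\times\dots\times V_h$, that satisfy Item~\ref{it:colors} of Lemma~\ref{lemma:core}. This measure is the one given to the next round.

The resulting sets are aligned. Indeed, by downward induction on $j$, the product $X_{j+1}\times\dots\times X_h$ lies in the support of the measure produced in round $j$. Now let $i<j<l$ and $(u,v,z)\in X_i\times X_j\times X_l$. Whether this triple is an edge does not depend on $v$, by round $j$, and does not depend on $z$, by round $l$.

\begin{proof}[Proof of Theorem~\ref{theo:all}]
Put $\d=\g/(2hC_1)$ and
$$m_1=h^2T,\qquad L_i=m_i/\d,\qquad m_{i+1}=hL_i,\qquad\e=c_1\d L_h^{-3/2}.$$
Assume that $N\ge e^{2L_h/\e}$. We start with the constant weighting $1$, whose cost is $0$, and in round $i$ we apply Lemma~\ref{lemma:core} with $m_i$ and $L_i$. Our choice of $\e$ gives $\e\le c_1/L_i$, $\e T\sqrt{L_i}\le\d$ and $h^2T^2\le m_i/\e$, as the lemma requires.

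The measure $\nu$ produced in round $i$ comes from the star weighting with vertex weights $Ne^{-L_i/\e}\nu_j$ and with edge weights $1$. Its cost is at most $hL_i=m_{i+1}$, so the next round can proceed. Each round lowers the average of $\Psi$ by at most $C_1\d$, so this average stays at least $\g/2\ge C_1\d$.

After round $h$, the average is the density of $S$ in $X_1\times\dots\times X_h$, and Claim~\ref{claim:aligned} applies. We have $2L_h/\e=(2/\g)^{O(1)}T^{5/2}$, so we may take $T=\lfloor(\g/2)^{O(1)}(\log n)^{2/5}\rfloor$. This proves the theorem, which is vacuous if $T=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:tetra}]
Here $h=4$. Put $\d=\g/(60+4C_1)$ and
$$L=T/\d,\qquad m_3=L/\d,\qquad L_3=m_3/\d,\qquad m_4=4L_3,\qquad L_4=m_4/\d,\qquad\e=c_1/L_4 .$$
Assume that $N\ge e^{2L_4/\e}$, and note that $T\le q$.

\medskip\noindent\emph{Round 1.}
Let $X_1$ consist of the $T$ vertices of $V_1$ that lie in the most members of $S$, and keep the uniform measure on $V_2\times V_3\times V_4$. The function $\Psi$ of round 2 then has average at least $\g$.

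\medskip\noindent\emph{Round 2.}
Condition on the colors. By Claim~\ref{claim:condition} the expected cost is at most $\e T^2+4T\le5T$, so some choice of colors has value at least $\g-15\d$. Apply Lemma~\ref{lemma:reg}. We obtain a measure $Q=\mu F$ as in~(\ref{eq:star}), with $\E_Q\Psi\ge\g-15\d$, on whose support the colors are constant. Here $x\in V_2$, $y=(y_3,y_4)$ and $F(x,y)=f_3(x,y_3)f_4(x,y_4)$.

For $X=(x^1,\dots,x^T)$ define
$$\Lambda(X,y)=Z(y)^{1-T}\prod_{a=1}^TF(x^a,y)\quad\text{if }Z(y)\ge\d,$$
and $\Lambda(X,y)=0$ otherwise. With averages taken according to the $\mu_i$, put
$$z(X)=\E_y\Lambda(X,y),\qquad\phi_j(y_j)=\prod_{a=1}^Tf_j(x^a,y_j),\qquad b(X)=\E\phi_3\cdot\E\phi_4 .$$
Then $\kappa:=\E_Xz(X)=\E\, Z\one_{\{Z\ge\d\}}\ge1-\d$, and $\E_Xb(X)=\E Z^T\le e^{4L}$ by~(\ref{eq:upper}).

Choose $(X,y)$ with density $\Lambda/\kappa$. Given $y$, the vertices $x^a$ are independent, and each $(x^a,y)$ has the law $Q$ conditioned on $Z\ge\d$. So the function $\Psi_X(y)=\frac1T\sum_a\Psi(x^a,y)$ has expectation at least $\g-16\d$. The probability that two of the $x^a$ coincide is at most $T^2e^{2L+L/\e}/(\d N)\le\d$.

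The law of $y$ given $X$ comes from the weighting $w^X$ of $V_3\times V_4$ whose only nontrivial function is
$$w^X_{34}(y)=\d^Te^{-2TL-2L/\e}\cdot N^2\mu_3(y_3)\mu_4(y_4)\Lambda(X,y)\in[0,1].$$
We have $\|w^X\|=\d^Te^{-2TL-2L/\e}z(X)$. Applying~(\ref{eq:I}) with the product of the measures $\mu_j\phi_j/\E\phi_j$ gives
$$I(Q_{w^X})\le T\log(1/\d)+\log\big(b(X)/z(X)\big).$$
By Jensen's inequality, $\log(b(X)/z(X))$ has expectation at most $\log(e^{4L}/\kappa)$, and $\log(1/z(X))$ has expectation at most $\log(1/\kappa)$. Since $T\log(1/\d)\le L$ and $\e T\le1$, the expectation of $\cost(w^X)$ is at most $10L+2\le12L$.

It follows that some $X$ with distinct entries satisfies
$$\E_{Q_{w^X}}\Psi_X-\frac{\d}{L}\cost(w^X)\ge\g-29\d>0 .$$
Let $X_2$ be its set of entries. Then $\cost(w^X)\le m_3$, and $\Psi_X$, which is the function of round 3, has average at least $\g-29\d$. Every $y\in\supp Q_{w^X}$ has $(x^a,y)\in\supp Q$ for all $a$, so the requirement on supports and colors holds.

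\medskip\noindent\emph{Rounds 3 and 4.}
A weighting of two classes is a star weighting. Apply Lemma~\ref{lemma:core} with $(m_3,L_3)$ and then with $(m_4,L_4)$, as in the previous proof. Condition~(\ref{eq:cases}) holds because $r=1$ and $r=0$, respectively. The final density is at least $\g-29\d-2C_1\d\ge\g/2$, so Claim~\ref{claim:aligned} applies. This time $2L_4/\e=(2/\g)^{O(1)}T^2$, so we may take $T=\lfloor(\g/2)^{O(1)}\sqrt{\log n}\rfloor$.
\end{proof}

\section{An Optimal Bound for Graph Blowups}\label{sec:graph}

In this section we prove Theorem~\ref{theo:graph}. We cannot afford to lose a factor of $\g$ by shrinking, so we keep all the edge conditions in the weighting. Here $\Gamma$ is always a complete graph and $\e=1/(2t)$, so that $q=t$.

\begin{claim}\label{claim:graph}
There is $C_2\ge1$ such that the following holds for $0\le r<h$, $m\ge1$ and $t\ge C_2m^2$. Let $w$ be a weighting of $V_0\times\dots\times V_r$ with $\cost(w)\le m$, where $|V_0|\ge e^{C_2mt}$. Then there are a set $X_0\subseteq V_0$ of size $t$ and a weighting $w'$ of $V_1\times\dots\times V_r$ such that $\cost(w')\le C_2m$ and $X_0\times\supp Q_{w'}\subseteq\supp Q_w$.
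\end{claim}

\begin{proof}
Apply Lemma~\ref{lemma:reg} with $\Psi\equiv1$ and $L=3m$, and replace $w$ by the result. Then $Q=Q_w$ satisfies $I(Q)\le m$. Let $f_j=f_{0j}$, let $F=\prod_jf_j$, and let $Z$ be the star count. Let $W(y)$ indicate that $w_{jl}(y_j,y_l)>0$ for all $1\le j<l\le r$.

Fix an even $p\in[3L,4L]$. By~(\ref{eq:Lp}) and Markov's inequality, there is $\eta=O(L/t)$, with $\eta\le1/2$, such that $\mu(Z<1-\eta)\le2^{-p}$. Every event $B$ satisfies the standard entropy inequality
$$Q(B)\log\frac1{\mu(B)}\le I(Q)+\log2\le L .$$
It shows first that $Q(Z<1-\eta)\le1/2$. The set $Y=\{y:W(y)=1,\ Z(y)\ge1-\eta\}$ therefore has $Q(Y)\ge1/2$, and a second application gives $\m��(Y)\ge e^{-2L}$.

For $X=(x^1,\dots,x^t)\sim\mu_0^t$, put
$$\phi_j=\prod_af_j(x^a,\cdot),\qquad z(X)=\E_y\,W(y)\prod_j\phi_j(y_j),\qquad b(X)=\prod_j\E\phi_j .$$
For $y\in Y$, the measure $\mu_0F(\cdot,y)/Z(y)$ gives each vertex probability at most $2e^{rL+L/\e}/|V_0|\le t^{-2}$. So $t$ independent samples from it are distinct with probability at least $1/2$. Hence
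$$\E\big[z(X)\one_{\{x^1,\dots,x^t\text{ distinct}\}}\big]\ge\tfrac12\mu(Y)(1-\eta)^t\ge e^{-O(L)}.$$
On the other hand, $\E b(X)=\E Z^t\le e^{r^2L}$ by~(\ref{eq:upper}). So some $X$ with distinct entries has $z(X)\ge e^{-O(L)}(1+b(X))$. Let $X_0$ be its set of entries, and define
$$w'_{jl}=\one_{\{w_{jl}>0\}},\qquad w'_j=e^{-L/\e-tL}|V_j|\mu_j\phi_j .$$
Then $\|w'\|=e^{-r(L/\e+tL)}z(X)$, and~(\ref{eq:I}) gives $I(Q_{w'})\le\log(b(X)/z(X))$. Thus $\cost(w')=O(L)$. Finally, all the functions of $w$ are positive on $X_0\times\supp Q_{w'}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:graph}]
Choose $V_1,\dots,V_h$ and $S$ as in Section~\ref{sec:main}. Let $w_{ij}$ be the indicator of the edges of $G$ for $ij\in E(H)$, and let all other weights be $1$. Then $Q_w$ is uniform on $S$, and $\cost(w)\le m:=2\log(1/\g)$ by~(\ref{eq:I}). Applying Claim~\ref{claim:graph} to each class in turn gives sets of size $t$ whose product lies in $S$. All the costs are at most $C_2^hm$, so this requires only $t\ge C_2^{2h+1}m^2$ and $\log\lfloor n/h\rfloor\ge C_2^{h+1}mt$. Both conditions hold for the stated $t$ if $c$ is small and $n$ is large.
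\end{proof}

\appendix

\section{Proof of Lemma~\ref{lemma:count}}\label{sec:appendix}

For an $(\e,L)$-spread function $f$ and $\phi\colon X\to\mathbb R$, write $A\phi(y)=\E_xf(x,y)\phi(x)$. Suppose that $0\le\phi\le1$ and $s>0$. Applying Definition~\ref{def:spread} with $\psi$ the indicator of $\{A\phi\ge s\}$ gives
\begin{equation}\label{eq:tail}
\Pr(A\phi\ge s)\le e\,(\alpha/s)^{1+1/\e},\qquad\text{where }\alpha=(\E\phi)^{1/(1+\e)} .
\end{equation}

\begin{proof}[Proof of~(\ref{eq:upper})]
Since $1+1/\e\ge2q$, integrating~(\ref{eq:tail}) gives $\E(A\phi)^q\le(1+e)\alpha^q$. By scaling, if $0\le\phi\le K$ with $K\ge1$, then
$$\E(A\phi)^q\le4\sqrt K\,(\E\phi)^{q/(1+\e)} .$$
Let $Z_j$ be the star count of $f_1,\dots,f_j$. Apply this inequality with $f=f_j$ and $\phi=\prod_{i<j}f_i(\cdot,y_i)$, and average over $y_1,\dots,y_{j-1}$. Using Jensen's inequality and $\E Z_{j-1}^q\ge1$, we get $\E Z_j^q\le4e^{(j-1)L/2}\,\E Z_{j-1}^q$. Since $Z_1\equiv1$, the bound follows by induction.
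\end{proof}

From now on we assume that $\e L\le c_0$, with $c_0$ small. The two \emph{codegree functions} of $f$ are
$$M(y,y')=\E_xf(x,y)f(x,y')\qquad\text{and}\qquad M'(x,x')=\E_yf(x,y)f(x',y).$$
Spreadness is symmetric in $X$ and $Y$, so whatever we prove for $M$ also holds for $M'$. Putting $v_y=f(\cdot,y)-1\in L^2(X)$, we have $M(y,y')-1=\langle v_y,v_{y'}\rangle$.

\begin{claim}\label{claim:high}
For even $p$ with $L\le p\le q$ we have $\|M-1\|_p\le4e^4\e p$.
\end{claim}

\begin{proof}
Every moment $\E(M-1)^j=\|\E_yv_y^{\otimes j}\|^2$ is nonnegative. Expanding $M^q$ in powers of $M-1$ and using~(\ref{eq:upper}), we get
$$e^{4L}\ge\E M^q\ge\binom qp\E(M-1)^p\ge(q/p)^p\,\E(M-1)^p .$$
The claim follows on taking $p$-th roots.
\end{proof}

\begin{claim}\label{claim:op}
If $\|g\|_2=1$ then $\|Ag-\E g\|_2=O(\sqrt\e)$.
\end{claim}

\begin{proof}
First let $|u|\le1$ and $\E u=0$. Applying~(\ref{eq:tail}) to $(1\pm u)/2$ gives $\Pr(|Au|\ge s)\le4e(1+s)^{-1/\e}$. Since $|Au|\le1$, it follows that $\|Au\|_2=O(\e)$.

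Now put $K=\e^{-1/2}$, $g_1=g\one_{\{|g|\le K\}}$ and $g_2=g-g_1$. By the above, $\|Ag_1-\E g_1\|_2=O(\e K)$. Let $q'=q/(q-1)\le2$. Then $\E|g_2|^{q'}\le K^{q'-2}$, so $\|g_2\|_{q'}\le K^{-1+2/q}=O(\sqrt\e)$. Also $\|M'\|_q\le e^{4L/q}=O(1)$. By H\"older's inequality,
$$\|Ag_2-\E g_2\|_2^2\le\|Ag_2\|_2^2=\E M'(x,x')g_2(x)g_2(x')\le\|M'\|_q\|g_2\|_{q'}^2=O(\e).$$
Adding the two bounds proves the claim.
\end{proof}

The next claim gains a factor of $\sqrt L$ over Claim~\ref{claim:high}, by showing that the moments of $M-1$ grow about as fast as Gaussian moments.

\begin{claim}\label{claim:low}
We have $\|M-1\|_2=O(\e\sqrt L)$.
\end{claim}

\begin{proof}
Let $v,v'$ be independent copies of $v_y$. Let $\Sigma=\E\,v\otimes v$ have eigenvalues $\lambda_i\ge0$, the largest being $\lambda$. Since $\langle g,\Sigma g\rangle=\|Ag-\E g\|_2^2$, Claim~\ref{claim:op} gives $\lambda=O(\e)$. Put
$$\tau=\|M-1\|_2^2=\sum_i\lambda_i^2=\E\langle v,\Sigma v\rangle,$$
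and assume $\tau>0$. Let $j=\lceil L\rceil$, and let $D=(2j-1)!!\ge(j/e)^j$ be the $2j$-th moment of a standard Gaussian.

Let $\zeta,\zeta'$ be independent centered Gaussian vectors with covariance $\Sigma$, independent of $v$. By Jensen's inequality,
$$\E\langle v,\zeta\rangle^{2j}=D\,\E\langle v,\Sigma v\rangle^j\ge D\tau^j .$$
Also $\E\langle\zeta,\zeta'\rangle^{2j}=D\,\E R^j$, where $R=\sum_i\lambda_i^2\xi_i^2$ for independent standard Gaussians $\xi_i$. For $s\ge1$, Gaussian integration by parts gives
$$\E R^{s+1}=\tau\,\E R^s+2s\,\E\Big[R^{s-1}\sum_i\lambda_i^4\xi_i^2\Big]\le(\tau+2s\lambda^2)\,\E R^s .$$
Hence $\E R^j\le(\tau+2j\lambda^2)^j$. Cauchy--Schwarz for the tensors $\E v^{\otimes2j}$ and $\E\zeta^{\otimes2j}$ now yields
$$D^2\tau^{2j}\le\E\langle v,v'\rangle^{2j}\cdot D(\tau+2j\lambda^2)^j .$$
Taking $j$-th roots and using Claim~\ref{claim:high} with $p=2j$, we get $j\tau^2=O(\e^2j^2)\cdot(\tau+\e^2j)$. Therefore $\tau=O(\e^2j)$.
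\end{proof}

\begin{proof}[Proof of~(\ref{eq:L2})]
Let $M_j'$ be the codegree function of $f_j$ on $X\times X$. Since $\E M_j'=1$,
$$\|Z-1\|_2^2=\E\prod_jM_j'-1=\sum_{J\subseteq\{1,\dots,r\},\ |J|\ge2}\E\prod_{j\in J}(M_j'-1).$$
By H\"older's inequality, it suffices to show that $\E|M_j'-1|^s=O(\e^2L)$ for $2\le s\le h$. Let $p$ be the largest even integer with $4e^4\e p\le1/2$. Then $\max(L,h)\le p\le q$, and Claims~\ref{claim:high} and~\ref{claim:low} give
$$\E|M_j'-1|^s\le\E(M_j'-1)^2+\E(M_j'-1)^p\le O(\e^2L)+2^{-p}=O(\e^2L),$$
as required.
\end{proof}

\begin{proof}[Proof of~(\ref{eq:Lp})]
We have $Z-1=\sum_{|J|\ge2}\Delta_J$, where $\Delta_J(y)=\E_x\prod_{j\in J}(f_j(x,y_j)-1)$. Define
$$B_j(x^1,\dots,x^p)=\E_y\prod_{a=1}^p\big(f_j(x^a,y)-1\big).$$
Then $\E\Delta_J^p=\E\prod_{j\in J}B_j$. So by H\"older's inequality it suffices to show that $\E|B_j|^s\le(O(\e p))^p$ for $2\le s\le h$.

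Let $M_j$ be the codegree function of $f_j$ on $Y_j\times Y_j$. By Claim~\ref{claim:high}, $\E B_j^2=\E(M_j-1)^p\le(4e^4\e p)^p$. Moreover, $|B_j|$ is at most a sum of $2^p$ star counts with center $Y_j$ and at most $p$ leaves. By~(\ref{eq:upper}) and $\e Lp\le1$, each of them has $q$-norm at most $e^{p^2L/q}\le e^{4p}$. Thus $\|B_j\|_q\le K/2$ for $K=2(2e^4)^p$. Splitting according to whether $|B_j|\le K$, we obtain
$$\E|B_j|^s\le K^{s-2}\,\E B_j^2+K^{s-q}\,\E|B_j|^q\le K^s\big((4e^4\e p)^p+2^{-q}\big).$$
Finally, $(q/p)^p\le\binom qp\le2^q$, so $2^{-q}\le(4\e p)^p$. This completes the proof.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{BE} B. Bollob\'as and P. Erd\H{o}s, On the structure of edge graphs, Bull. London Math. Soc. 5 (1973).

\bibitem{CFS1} D. Conlon, J. Fox and B. Sudakov, Large almost monochromatic subsets in hypergraphs, Israel J. Math. 181 (2011).

\bibitem{CFS2} D. Conlon, J. Fox and B. Sudakov, Erd\H{o}s--Hajnal-type theorems in hypergraphs, J. Combin. Theory Ser. B 102 (2012).

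\bibitem{DLR} R. Duke, H. Lefmann and V. R\"odl, A fast approximation algorithm for computing the frequencies of subgraphs in a given graph, SIAM J. Comput. 24 (1995).

\bibitem{Erdos} P. Erd\H{o}s, On extremal problems of graphs and generalized graphs, Israel J. Math. 2 (1964).

\bibitem{ES} P. Erd\H{o}s and M. Simonovits, Supersaturated graphs and hypergraphs, Combinatorica 3 (1983).

\bibitem{FHHK} Y. Filmus, H. Hatami, K. Hosseini and E. Kelman, Sparse graph counting and Kelley--Meka bounds for binary systems, FOCS 2024.

\bibitem{FLW} J. Fox, S. Luo and Y. Wigderson, Extremal and Ramsey results on graph blowups, J. Comb. 12 (2021).

\bibitem{FWZ} J. Fox, Y. Wigderson and Y. Zhou, Finding blowups one vertex at a time, arXiv:2605.23301.

\bibitem{GHW} A. Gir\~ao, Z. Hunter and Y. Wigderson, Blowups of triangle-free graphs, Advances in Combinatorics.

\bibitem{GSW} L. Gishboliner, A. Shapira and Y. Wigderson, Regularity for hypergraphs with bounded VC$_2$ dimension, preprint, 2025.

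\bibitem{Gowers} W. T. Gowers, Hypergraph regularity and the multidimensional Szemer\'edi theorem, Ann. of Math. 166 (2007).

\bibitem{KLM} Z. Kelley, S. Lovett and R. Meka, Explicit separations between randomized and deterministic Number-on-Forehead communication, STOC 2024.

\bibitem{KL} Z. Kelley and X. Lyu, More efficient sifting for grid norms, and applications to multiparty communication complexity, preprint, 2025.

\bibitem{KM} Z. Kelley and R. Meka, Strong bounds for 3-progressions, FOCS 2023.

\bibitem{KS} J. Koml\'os and M. Simonovits, Szemer\'edi's regularity lemma and its applications in graph theory, in: Combinatorics, Paul Erd\H{o}s is Eighty, Vol. 2, 1996.

\bibitem{MS} G. Moshkovitz and A. Shapira, A tight bound for hypergraph regularity, Geom. Funct. Anal. 29 (2019).

\bibitem{NRS} B. Nagle, V. R\"odl and M. Schacht, The counting lemma for regular $k$-uniform hypergraphs, Random Structures Algorithms 28 (2006).

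\bibitem{N1} V. Nikiforov, Graphs with many $r$-cliques have large complete $r$-partite subgraphs, Bull. London Math. Soc. 40 (2008).

\bibitem{N2} V. Nikiforov, Graphs with many copies of a given subgraph, Electron. J. Combin. 15 (2008).

\bibitem{RS} V. R\"odl and M. Schacht, Complete partite subgraphs in dense hypergraphs, Random Structures Algorithms 41 (2012).

\bibitem{RSk} V. R\"odl and J. Skokan, Regularity lemma for $k$-uniform hypergraphs, Random Structures Algorithms 25 (2004).

\bibitem{Sid} V. M. Sidel'nikov, New bounds for densest packing of spheres in $n$-dimensional Euclidean space, Math. USSR-Sb. 24 (1974).

\end{thebibliography}

\end{document}
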